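\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\frs}{\mathfrak{s}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\ord}{\mathrm{ord}}
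\newcommand{\red}{\mathrm{red}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Std}{\mathrm{Std}}
\newcommand{\Sym}{\mathrm{Sym}}

\begin{document}

\title[Hecke eigensystems of Drinfeld cuspforms]{The Cartier operator and Hecke eigensystems of Drinfeld cuspforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a power of a prime $p$. We determine all systems of Hecke eigenvalues which occur in the space of Drinfeld cuspforms over $\bF_q[t]$ of given weight $k\geq 2$, level $\Gamma_1(\frn)$ and character, both over $\bC_\infty$ and modulo any prime $\wp$. Each system is the resultant with a polynomial $H$. It occurs if and only if a linear equation $\cC(Z\kappa/H^2)=\kappa$ has a non-zero polynomial solution $\kappa$ with prescribed zeros, where $\cC$ is the Cartier operator and $Z$ runs through a finite list determined by the weight, level and character. No assumption is made on $p$ or on the eigensystem. As an application we prove a level lowering theorem for eigenforms of arbitrary slope.
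\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $q=p^f$ be a power of a prime $p$. For elliptic modular forms, modularity theorems and Serre's conjecture describe the systems of Hecke eigenvalues which occur in a given weight and level. The description is by two-dimensional Galois representations, and much of our understanding of congruences between modular forms depends on it.

For Drinfeld modular forms over $A=\bF_q[t]$, Hattori \cite{Hat1} built a geometric $\wp$-adic theory and found the restriction which a congruence imposes on weights. Families and slopes have been studied since then (see for example \cite{NR,Hat2,Hat3}), but it has remained unclear which eigensystems exist. B\"ockle \cite{Boe1,Boe2} attached to each cuspidal eigenform a $\tau$-sheaf of rank one and an algebraic Hecke character, and Goss \cite{Gos} asked which of these objects are modular (see also \cite[\S1.2]{Per}). Powers of the Carlitz character and their twists by Dirichlet characters were realized by Petrov \cite{Pet} and Perkins \cite{Per}. Computations such as those of \cite{BGP} exhibit many eigensystems of other kinds.

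The difficulty is that B\"ockle's Galois representations have dimension one. Algebraic Hecke characters vary in families of arbitrarily large dimension, and only finitely many of them occur in a given weight and level. In this paper we find the equations which cut out the modular ones.

Let $\kk$ be an algebraically closed field of characteristic $p$. The ring $R=A\otimes_{\bF_p}\kk$ is a product of $f$ copies of $\kk[t]$. A \emph{point} is a ring homomorphism $z:A\to\kk$, or equivalently a maximal ideal of $R$. Let $\pi_z\in R$ be equal to $z(t)-t$ on the factor containing $z$ and to $1$ on the others. We say that $H\in R$ is \emph{normalized} if it is a finite product $\prod_z\pi_z^{b_z}$, and \emph{reduced} if moreover $b_z\leq p-1$ for all $z$. For such an element put
\[
\chi_H(a)=\prod_z z(a)^{b_z}\qquad(a\in A).
\]
Let $\cC$ be the $\kk$-linear extension of the Cartier operator of $F=\bF_q(t)$ to rational differentials on $\mathrm{Spec}(R)$. Denote by $\langle b\rangle$ the least non-negative residue of $b$ modulo $p$, and put
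\[
\rho(k,b)=\min\{\langle b\rangle,\langle b-k-1\rangle\}.
\]

\begin{dfn}\label{DfnAdm}
A pair $(Z,H)$ of reduced elements is \emph{admissible} if it satisfies the following two conditions.
\begin{itemize}
\item[(A1)] $\chi_Z(c)=\chi_H(c)^2$ for all $c\in\bF_q^\times$.
\item[(A2)] There is a non-zero $\kappa\in R\,dt$ such that
\[
\cC\left(\frac{Z}{H^2}\,\kappa\right)=\kappa,\qquad \ord_y\kappa\geq\rho(\ord_yZ,\ord_yH)\ \text{ for all points }y.
\]
\end{itemize}
\end{dfn}

The equation bounds the degree of $\kappa$, so (A2) says that an explicit finite matrix has a non-zero kernel.

Take $\kk=\bC_\infty$ and let $\theta:A\to\bC_\infty$ be the inclusion. For $n=\sum n_ip^i$ written in base $p$, put $\Theta_n=\prod_i\pi_{\theta^{p^i}}^{n_i}$. Define finite sets $J_n$ by $J_{-1}=\emptyset$, $J_0=\{0\}$ and
\[
J_{a+pb}=
\begin{cases}
pJ_b\cup(a+1+pJ_{b-1})&(0\leq a\leq p-2),\\
pJ_b&(a=p-1).
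\end{cases}
\]
A character $\varepsilon$ of $(A/\frn)^\times$, extended by zero, equals $\chi_{Z_\varepsilon}$ for a unique reduced element $Z_\varepsilon$. For $\frn=1$ we have $Z_\varepsilon=1$. We take $\Gamma_1(\frn)$ inside $\mathit{SL}_2(A)$, so that all types are included. The Hecke operators $T_P$ at monic primes $P$ are normalized as in \cite{Hat2}. For $P\mid\frn$ they are the operators $U_P$.

\begin{thm}[Corollary to Theorem \ref{AllSlopes}]\label{MainDMF}
Let $k\geq2$, let $\frn\in A$ be monic and let $\varepsilon$ be a character modulo $\frn$. Let $(\lambda_P)_P$ be a family in $\bC_\infty$ with $\lambda_P\neq0$ for $P\mid\frn$. Then $(\lambda_P)_P$ is the eigensystem of an eigenform in $S_k(\Gamma_1(\frn),\varepsilon)$ if and only if
\[
\lambda_P=\theta(P)^j\chi_H(P)\quad\text{for all }P
\]
with some $j\in J_{k-2}$ and some $H$ such that $(\Theta_{k-2-2j}Z_\varepsilon,H)$ is admissible.
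\end{thm}

The condition at $P\mid\frn$ only serves to shorten the statement. For a reduced element $Z=\prod\pi_z^{k_z}$, let $L_Z$ be the tensor product of the representations $\Sym^{k_z}$, on which $M_2(A)$ acts through $z$. Let $S(L_Z)$ be the space of modular symbols for $\mathit{SL}_2(A)$ with coefficients in $L_Z$. The space $S_k(\Gamma_1(\frn),\varepsilon)$ and its reduction modulo any prime are successive extensions of twists of such spaces. Thus the following theorem also determines the eigensystems of infinite slope, and the weights in which a given system modulo $\wp$ occurs.

\begin{thm}[Theorems \ref{Necessity} and \ref{Sufficiency}]\label{Main}
Let $\kk$ be any algebraically closed field of characteristic $p$ and let $Z$ be reduced. Then $H\mapsto\chi_H$ is a bijection from the set of $H$ such that $(Z,H)$ is admissible onto the set of Hecke eigensystems occurring in $S(L_Z)$.
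\end{thm}

For $\kk=\bar{\bF}_p$ the modules $L_Z$ are Serre weights, and Theorem \ref{Main} plays the role of Serre's conjecture together with its weight part. We do not determine the multiplicities of the eigensystems. The next theorem illustrates how the criterion is used.

\begin{thm}[\S\ref{SubsecLevel}]\label{MainLevel}
Let $\wp\nmid\frn$ be a prime, $r\geq 1$ and $\varepsilon$ a character modulo $\frn$. Let $(\lambda_P)_P$ be an eigensystem of any slope in $S_k(\Gamma_1(\frn\wp^r),\varepsilon)$. Suppose that it is unramified at $\wp$, in the sense that $\lambda_P=\chi_H(P)$ for all $P\neq\wp$, where $H$ is normalized and $\chi_H(\wp)\neq0$. Then $\chi_H$ occurs in $S_k(\Gamma_1(\frn\wp),\varepsilon)$. If $\chi_H(\wp)^2\neq\varepsilon(\wp)\theta(\wp)^{k-2}$, then it occurs in $S_k(\Gamma_1(\frn),\varepsilon)$.
\end{thm}

The idea behind Definition \ref{DfnAdm} is that B\"ockle's character is the unit root part of an object of rank two, whose Hasse invariant is $H$ and whose Kodaira--Spencer form is $\kappa$. In the proof we let the roots of $Z$ move independently. When they are algebraic over $\bF_p$, a non-Eisenstein eigensystem lifts to a cuspidal automorphic representation. We then obtain $\kappa$ from Abe's isocrystal \cite{Abe} by choosing a lattice in the manner of Ribet \cite{Rib}. A theorem on generic ordinarity allows us to pass from these points to the generic point, and from there to all points. For the converse we add roots above an auxiliary prime, as in the Taylor--Wiles method. We show that the variety of all solutions then becomes irreducible, and we reach its generic point by deforming a twisted Eisenstein eigensystem.

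The link between connections of rank two in characteristic $p$ and differentials fixed by the Cartier operator comes from the work of Mochizuki \cite{Moc} and Bouw--Wewers \cite{BW}. At simple roots of $H$, the vanishing of the residues of $Z\kappa/H^2$ is the Bethe equation of the Gaudin model, and we use its well-known Wronskian form (see \cite{MTV}). The filtration of spaces of Drinfeld cuspforms by irreducible coefficient modules is due to B\"ockle--Gr\"af--Perkins \cite{BGP}.

In \S\ref{SecChar} we collect elementary facts on the characters $\chi_H$ and on the equation in (A2). In \S\ref{SecSymb} we study modular symbols and prove generic ordinarity. The differential $\kappa$ is constructed over finite fields in \S\ref{SecConn}. The two directions of Theorem \ref{Main} are proved in \S\ref{SecNec} and \S\ref{SecSuf}, and \S\ref{SecApp} contains the consequences for Drinfeld cuspforms and examples.

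\section{Hecke characters and the Cartier operator}\label{SecChar}

\subsection{Characters attached to polynomials}

Fix $\iota_0:\bF_q\to\kk$ and index the factors of $R$ by the embeddings $\iota_0^{p^i}$, $i\in\bZ/f\bZ$. Let $K$ be the total ring of fractions of $R$ and write $h_i$ for the components of $h\in K$. We use the coordinate $x=-t$, so that $h\in R$ is normalized if and only if every $h_i$ is monic in $x$. The $p$-th power map of $A$ extends to a $\kk$-linear endomorphism $\sigma$ of $K$, with $(\sigma h)_i(x)=h_{i+1}(x^p)$. An element $\partial g=\sigma(g)/g$ with $g\in K^\times$ is called a \emph{coboundary}. We have
\[
\ord_y\partial g=p\,\ord_{y^p}g-\ord_yg,\qquad \partial\pi_{z^p}=\pi_z^p/\pi_{z^p}.
\]

A point with kernel $(P)\neq0$ is said to lie above $P$, and an injective point is called transcendental. The points above $P$ form one orbit under $y\mapsto y^p$. Put $|P|=q^{\deg P}$. If $h\in K$ is regular above $P$, put
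\[
\chi_h(P)=\prod_{y\mid P}h(y),
\]
and extend this multiplicatively to monic polynomials. For normalized $h$ this agrees with the earlier definition. We have $\chi_{\partial g}(P)=1$ if $g$ is a unit above $P$.

Let $H$ be normalized. Replacing $\pi_z^p$ by $\pi_{z^p}$ as long as possible, we obtain a reduced element $H^\red$. It satisfies $\chi_H=\chi_{H^\red}$ and $H=H^\red\partial g$ with $g$ normalized. By a point of $U=\mathrm{Spec}(A[1/\frn])$ we mean a point $y$ with $y(\frn)\neq0$.

\begin{lem}\label{Unique}
\begin{enumerate}
\item If $h\in K^\times$ and $\chi_h(P)=1$ for almost all $P$, then $h$ is a coboundary.
\item Let $H$ be reduced and let $H_0\in K^\times$ be regular on $U$. Suppose $\chi_{H_0}(P)=\chi_H(P)$ for all $P\nmid\frn$. Then $H_0=H\partial g$ with $g$ regular on $U$. If $g$ has a zero above $P\nmid\frn$, then $\chi_H(P)=0$. If $g$ has a transcendental zero, then $g$ and $H$ have a common transcendental zero.
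\item A reduced element $H$ is determined by the values $\chi_H(P)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Modulo coboundaries, $h$ is the product of a constant $c$, placed on one factor of $R$, and of $\prod\pi_w^{e_w}$, where the points $w$ lie in distinct orbits. Then
\[
c^{\deg a}\prod_w w(a)^{e_w}=1
\]
for all monic $a$ prime to some $a_0\neq0$. We may assume that each algebraic $w$ kills $a_0$.

Let $w_1,\dots,w_n$ be the transcendental ones. The group of vectors $(w_j(a_0b))_j$ with $b\in A$ is Zariski dense in $\kk^n$. Otherwise it would be killed by a non-zero additive polynomial, contradicting the linear independence of the distinct homomorphisms $w_j^{p^i}$. Hence, for $N$ large, no non-zero polynomial of a given degree vanishes at all the vectors $(w_j(a))_j$ with $a$ monic of degree $N$ and $a\equiv1\bmod a_0$. It follows that $e_{w_j}=0$ and that $c^N=1$ for all large $N$, so $c=1$. By the Chinese remainder theorem, $|P|-1$ divides $e_w$ if $w$ lies above $P$. Since $\pi_w^{|P|-1}$ is a coboundary, (1) follows.

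(2) Write $H_0=H\partial g$. Suppose that the minimum $\gamma$ of the orders of $g$ on $U$ is negative, and is attained at $y^p$. Then
\[
0\leq\ord_yH_0=\ord_yH+p\gamma-\ord_yg\leq(p-1)(1+\gamma)\leq0.
\]
Thus $\ord_yg=\gamma$, $H(y)=0$ and $H_0(y)\neq0$. We can repeat this along the backward orbit of $y$. As $g$ has finitely many poles, $y$ lies above a prime $P$, and $\chi_H(P)=0\neq\chi_{H_0}(P)$. This contradiction shows that $g$ is regular on $U$.

If $g$ has a zero above $P\nmid\frn$, then $\sum_{y\mid P}\ord_y\partial g>0$ and so $\chi_{H_0}(P)=0$. If $g$ has a transcendental zero, it has such a zero $y$ with $g(y^p)\neq0$, and then $\ord_yH\geq\ord_yg>0$.

(3) If $H_0$ is also reduced, (2) with $\frn=1$ gives $\deg H_0=\deg H+(p-1)\deg g$ for the total degrees. By symmetry $g$ is constant, and so $H_0=H$.
\end{proof}

The next lemma is a variant for monic polynomials of the factorization of multiplicative polynomial maps into ring homomorphisms (compare \cite{DTV}).

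\begin{lem}\label{Factor}
Let $\chi$ be a multiplicative $\kk$-valued function on monic polynomials with $\chi(t)\neq0$. Suppose that on the $\bF_p$-affine space of monic polynomials of degree $N$ it is a polynomial function, of degree bounded independently of $N$. Then $\chi(a)=c^{\deg a}\chi_H(a)$ with $c\in\kk^\times$ and $H$ reduced.
\end{lem}
\begin{proof}
Put $B=\bF_q[1/t]$ and $I=t^{-1}B$. The formula $\psi(a/t^{\deg a})=\chi(a)/\chi(t)^{\deg a}$ defines a multiplicative function on $1+I$. Let $e$ be the least integer such that all $(e+1)$-fold finite differences of $\psi$ vanish. We may assume $e\geq1$. The $e$-fold difference of $\psi$ is multi-additive and independent of the base point. It therefore defines a non-zero linear form $\beta$ on $I^{\otimes e}\otimes\kk$, with tensor products over $\bF_p$. By multiplicativity,
\[
\beta(ha_1\otimes\dots\otimes ha_e)=\psi(h)\beta(a_1\otimes\dots\otimes a_e)\qquad(h\in1+I).
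\]
So if $\mathfrak{a}$ is the ideal of $B^{\otimes e}\otimes\kk$ generated by the elements $h^{\otimes e}-\psi(h)$, then $\beta$ kills $\mathfrak{a}(I^{\otimes e}\otimes\kk)$. Hence $\mathfrak{a}$ is proper. The Nullstellensatz gives ring homomorphisms $\phi_j:B\to\kk$ with $\psi=\prod_j\phi_j$ on $1+I$. Those with $\phi_j(1/t)=0$ are trivial on $1+I$. Each of the others defines a point $w_j$ with $w_j(t)=\phi_j(1/t)^{-1}$. Take $H=(\prod\pi_{w_j})^\red$.
\end{proof}

\subsection{The Cartier equation}

The operator $\cC$ maps the $i$-th component to the $(i+1)$-st. It sends $x^jdx/x$ to $x^{j/p}dx/x$ if $p\mid j$, and to zero otherwise. The same formula holds for the local parameters $x-x(y)$ and $x-x(y^p)$. Put $\deg(h\,dx)=\deg h+1$. Then $\cC(\sigma(h)\eta)=h\,\cC\eta$ and
\begin{equation}\label{EqnCartier}
\begin{gathered}
\ord_{y^p}\cC\eta\geq\lfloor\ord_y\eta/p\rfloor,\qquad\res_{y^p}\cC\eta=\res_y\eta,\\
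p\deg(\cC\eta)_{i+1}\leq\deg\eta_i.
\end{gathered}
\end{equation}
For $\psi\in K^\times$ put $\Sol(\psi)=\{\kappa\in K\,dx\mid\cC(\psi\kappa)=\kappa\}$. All components of a non-zero element of this space are non-zero, and
\begin{equation}\label{EqnGauge}
\Sol(\psi\,\partial g)=g\,\Sol(\psi).
\end{equation}
Define rational numbers $m_i=m_i(\psi)$ by
\[
(q-1)m_i=\sum_{j=0}^{f-1}p^j\deg\psi_{i+j},\quad\text{so that}\quad pm_{i+1}-m_i=\deg\psi_i.
\]
We have $m_i(\psi\,\partial g)=m_i(\psi)+\deg g_i$. Condition (A1) holds if and only if the $m_i(Z/H^2)$ are integers.

\begin{lem}\label{SolProp}
Let $\kappa\in\Sol(\psi)$ be non-zero.
\begin{enumerate}
\item We have $\deg\kappa_i\leq m_i$.
\item If $\psi$ is regular above $P$, then $\kappa$ has at most simple poles above $P$, and $\res_{y^p}\kappa=\psi(y)\res_y\kappa$ there. In particular $\kappa$ is regular above $P$ if $\chi_\psi(P)\neq1$.
\item If every $\psi_i$ is a monomial and $\kappa\in R\,dx$, then $\kappa_i$ is a constant multiple of $x^{m_i}dx/x$, and $\kappa$ is unique up to a scalar.
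\item If $\psi=1$, then $\kappa$ has a simple pole at every point above some prime.
\end{enumerate}
\end{lem}
\begin{proof}
The numbers $\mu_i=\deg\kappa_i-m_i$ satisfy $p\mu_{i+1}\leq\mu_i$, hence $q\mu_i\leq\mu_i$. This proves (1). In (2), the least order $a$ of $\kappa$ above $P$ satisfies $a\geq\lfloor a/p\rfloor$, so $a\geq-1$. The rest follows from (\ref{EqnCartier}). In (3), the numbers $\mu_i'=\ord_{x=0}\kappa_i+1-m_i$ satisfy $p\mu'_{i+1}\geq\mu'_i$, so they are non-negative. Together with (1) this gives the form of $\kappa_i$, and $\kappa_0$ determines the other components. In (4), $\kappa$ has a pole at some point by (1). A pole at $y^p$ forces a pole at $y$, so this point is algebraic, and (2) applies.
\end{proof}

\begin{lem}\label{Carry}
Let $Z$ be reduced and $H_0=H\partial g$, with $g$ regular at $y$. Suppose that $\kappa_0\in\Sol(Z/H_0^2)$ satisfies $\ord_y\kappa_0\geq\rho(\ord_yZ,\ord_yH_0)$. Then $\kappa=g^2\kappa_0$ lies in $\Sol(Z/H^2)$ and satisfies $\ord_y\kappa\geq\rho(\ord_yZ,\ord_yH)$.
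\end{lem}
\begin{proof}
Use (\ref{EqnGauge}), the congruence $\ord_yH\equiv\ord_yH_0+\ord_yg\bmod p$ and the inequality $\rho(k,b+1)\leq\rho(k,b)+1$.
\end{proof}

Suppose that $\kk$ carries a non-archimedean absolute value, and use the Gauss norm on polynomials. For $H\in R\cap K^\times$ we have
\begin{equation}\label{EqnGauss}
|\chi_H(P)|=\Bigl(\prod_i|H_i|\Bigr)^{\deg P}\quad\text{for almost all }P.
\end{equation}
Define $H^{[p]}\in R$ by $\sigma(H^{[p]})=H^p$. The equation in (A2) is equivalent to the polynomial identity
\begin{equation}\label{EqnPoly}
\cC(ZH^{p-2}\kappa)=H^{[p]}\kappa.
\end{equation}
So if all components of $Z$ and $H$ have norm one, any non-zero polynomial solution can be scaled so that it reduces to a non-zero solution over the residue field.

\section{Modular symbols}\label{SecSymb}

\subsection{The functor $S$}

Put $\Gamma=\mathit{SL}_2(A)$ and $G_0=\mathit{SL}_2(\bF_q)$. Let $\St$ and $\St_0$ be the groups of divisors of degree zero on the sets $\bP^1(F)$ and $\bP^1(\bF_q)$. By a \emph{module} we mean a finite dimensional $\kk$-vector space with a left action of the multiplicative monoid $M_2(A)$. For a module $V$ and monic $a\in A$, put
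\[
S(V)=(\St\otimes V)_\Gamma,\qquad T_a(s\otimes v)=\sum_{\mu\in\Gamma\backslash M_a}\mu s\otimes\mu v,
\]
where $M_a$ is the set of matrices of determinant $a$. In characteristic $p$ the usual Hecke relations become $T_{ab}=T_aT_b$. An eigensystem is thus a multiplicative function on monic polynomials.

Let $B$ denote the upper triangular subgroup. By Nagao's theorem \cite[Ch.~II, \S1.6]{Ser}, $\Gamma$ is the amalgam of $G_0$ and $B(A)$ over $B(\bF_q)$. The chain complex of the associated tree identifies the kernel $\St$ of $\bZ[\Gamma/B(A)]\to\bZ$ with the kernel of $\bZ[\Gamma/B(\bF_q)]\to\bZ[\Gamma/G_0]$. Hence $\St$ is induced from $\St_0$, and
\begin{equation}\label{EqnFinite}
S(V)=(\St_0\otimes V)_{G_0}.
\end{equation}
Since $\St_0\otimes\bZ_p$ is projective, the functor $S$ is exact. Over a $\bZ_p$-algebra it takes free modules of finite rank to projective ones and commutes with base change.

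We use two consequences for families. The occurrence of an eigensystem is a closed condition. Moreover, an eigensystem over the residue field of a discrete valuation ring lifts to a finite extension of that ring \cite[Lemme 6.11]{DS}.

Put $\frs=[0]-[\infty]$ and $[v]=\frs\otimes v$. The map $v\mapsto[v]$ is onto $S(V)$. Let $\cH_a$ be the set of matrices $\left(\begin{smallmatrix}\alpha&\beta\\\gamma&\delta\end{smallmatrix}\right)\in M_a$ with $\alpha,\delta$ monic, $\deg\gamma<\deg\alpha$ and $\deg\beta<\deg\delta$. The following formula of Merel type is known in weight two (see \cite{Tei2,Arm}).

\begin{lem}\label{Heil}
We have $T_a[v]=\sum_{\mu\in\cH_a}[\mu v]$.
\end{lem}
\begin{proof}
Suppose that $\mu\in\cH_a$ has $\gamma\neq0$. Let $c$ be the leading coefficient of $\gamma$ and $Q$ the quotient of $\alpha$ by $\gamma$. The matrix $\mu'$ with rows $c^{-1}(\gamma,\delta)$ and $c(Q\gamma-\alpha,Q\delta-\beta)$ lies in $\cH_a\cap\Gamma\mu$, and $\mu'^{-1}0=\mu^{-1}\infty$. By Euclidean division in the second column, $\mu\mapsto\mu'$ is a bijection onto the set of elements of $\cH_a$ with $\beta\neq0$. So $\cH_a$ is a union of chains which start with $\beta=0$ and end with $\gamma=0$. Each coset $\Gamma\mu_0$ contains exactly one chain, by the uniqueness of the Hermite normal form. The sum of $\mu^{-1}\frs$ over this chain is $\frs$, which gives the formula.
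\end{proof}

\subsection{Coefficient modules}

Let $\Sym^k(z)$ be the space of forms of degree $k$ in $X,Y$, with the action $(\mu\phi)(X,Y)=\phi((X,Y)z(\mu))$. For a normalized element $Z=\prod_j\pi_{z_j}$, with repetitions allowed, put $\Std(Z)=\bigotimes_j\Sym^1(z_j)$. For reduced $Z$ put $L_Z=\bigotimes_z\Sym^{\ord_zZ}(z)$. For normalized $D$, let $L_Z(D)$ be the twist of $L_Z$ by $\chi_D\circ\det$. This twist multiplies $T_a$ by $\chi_D(a)$.

Let $I_\frn$ be the module of functions on row vectors in $(A/\frn)^2$ which vanish outside the unimodular vectors. Let $I_{\frn,\varepsilon}$ be its submodule defined by $\phi(cv)=\varepsilon(c)\phi(v)$. For a prime $\wp$ put $Z_\wp=\prod_{y\mid\wp}\pi_y^{p-1}$. This is $Z_\varepsilon$ for the trivial character modulo $\wp$.

\begin{lem}\label{JH}
The modules $L_Z$ are irreducible. All composition factors of a tensor product of modules $\Sym^k(z)$ and $I_\frn$ have the form $L_Z(D)$. The roots of $ZD$ lie in the orbits of the points $z$ or above the prime factors of $\frn$.
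\end{lem}
\begin{proof}
Let $E_z$ be the operator $X\partial/\partial Y$ on the factor of $L_Z$ at $z$. The matrix $\left(\begin{smallmatrix}1&\beta\\0&1\end{smallmatrix}\right)$ acts by
\[
\sum_{0\leq l_z\leq\ord_zZ}\ \prod_z z(\beta)^{l_z}E_z^{l_z}/l_z!.
\]
The multiplicative functions $\prod z^{l_z}$ are distinct by Lemma \ref{Unique} (3), hence linearly independent. So each $E_z$ lies in the image of $\kk[\Gamma]$, and the same holds for the opposite operators. This proves irreducibility.

For $\Std(Z)$ we use induction on the number of tensor factors. By Steinberg's tensor product theorem, the composition factors of $\Sym^1(z)^{\otimes e}$ are twists of modules $\bigotimes_i\Sym^{e_i}(z^{p^i})$ with $e_i<p$. Such a factor is either $\Sym^e(z)$ with $e<p$, or a twist of a quotient of a shorter tensor product. This proves the assertion for $\Std(Z)$ and for its quotients.

Every function on $(A/\frn)^2$ is a polynomial in the $\bF_p$-linear maps to $\kk$. The module of these maps has composition factors $\Sym^1(z)$ with $z(\frn)=0$. The general case follows.
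\end{proof}

The next lemma is a form of Hida's independence of the weight.

\begin{lem}\label{Hida}
Put $\se=\diag(1,0)$. Let $W$ be a module whose composition factors are of the form $L_Z(D)$, with all roots of $ZD$ above prime factors of $\frn$. Suppose that $\se W$ is a line on which $\diag(a,0)$ acts by $\varepsilon(a)$, for a character $\varepsilon$ modulo $\frn$. Let $V$ be any module and suppose $\chi(P)\neq0$ for all $P\mid\frn$. Then $\chi$ occurs in $S(V\otimes W)$ if and only if it occurs in $S(V\otimes L_{Z_\varepsilon})$. This applies to $W=I_{\frn,\varepsilon}$.
\end{lem}
\begin{proof}
The idempotent $\se$ kills $L_Z(D)$ if $D\neq1$. It has rank one on $L_Z$, and $\diag(a,0)$ acts on its image by $\chi_Z(a)$. Hence exactly one factor of $W$ has $D=1$, and this factor is $L_{Z_\varepsilon}$. For any other factor, some $T_P$ with $P\mid\frn$ vanishes on $S(V\otimes L_Z(D))$. For $\phi\in I_{\frn,\varepsilon}$ we have $(\se\phi)(X,Y)=\varepsilon(X)\phi(1,0)$, which gives the last assertion.
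\end{proof}

\begin{lem}\label{Old}
Suppose that $\chi$ occurs in $S(L_Z\otimes I_{\wp,1})$ and that $\chi(\wp)^2\neq\chi_Z(\wp)$. Then some eigensystem of $S(L_Z)$ agrees with $\chi$ away from $\wp$.
\end{lem}
\begin{proof}
By Shapiro's lemma the first space is $(\St\otimes L_Z)_{\Gamma_0(\wp)}$. Let $\mathrm{pr}$ be its projection to $S(L_Z)$, let $\mathrm{tr}$ be the transfer in the other direction, and put $\sw_\wp=\left(\begin{smallmatrix}0&-1\\\wp&0\end{smallmatrix}\right)$. These maps commute with $T_P$ for $P\neq\wp$.

The operator $T_\wp$ is the sum over the $\Gamma_0(\wp)$-cosets of matrices in $M_\wp$ whose second row is a non-zero multiple of $(0,1)$ modulo $\wp$. These are the matrices $\gamma\sw_\wp$ with $\gamma\in\Gamma$ and $\gamma\notin\Gamma_0(\wp)$. Thus $T_\wp=(\mathrm{tr}\circ\mathrm{pr}-1)\sw_\wp$. If the conclusion fails, then $\mathrm{pr}$ vanishes on the $\chi$-eigenspace for the $T_P$ with $P\neq\wp$. On that space $T_\wp^2=\sw_\wp^2=\chi_Z(\wp)$, which is a contradiction.
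\end{proof}

\begin{lem}\label{Eis}
Let $V=\bigotimes_{j=1}^l\Sym^{k_j}(z_j)$ with $l\geq 1$ and $k_j\geq1$. If $\prod z_j^{k_j}$ is trivial on $\bF_q^\times$, then the constant eigensystem $1$ occurs in $S(V)$.
\end{lem}
\begin{proof}
An element $\phi\in V$ defines a function on row vectors in $A^2$. For $c\in\bP^1(F)$, viewed as a line of column vectors, let $v_c$ be a primitive row vector which kills $c$. Then $[c]\otimes\phi\mapsto\phi(v_c)$ is well defined and gives a linear form on $S(V)$. It does not vanish on $[\bigotimes_jX^{k_j}]$. Exactly one sublattice of $A^2$ of index $|P|$ contains $v_c$. Hence, up to units, $v_{\mu c}\mu$ equals $v_c$ for one coset in $\Gamma\backslash M_P$, and equals $Pv_c$ for the other $|P|$ cosets. So the linear form is fixed by $T_P$.
\end{proof}

\subsection{Bounded degree and generic ordinarity}

Let $V=\bigotimes_{j=1}^l\Sym^{k_j}(z_j)$ with $1\leq k_j\leq p-1$. The proof of the next lemma uses the power sum argument of Chevalley and Warning. De Vries \cite{dV2} used power sums in a related way to bound traces.

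\begin{lem}\label{Degree}
On monic polynomials of degree $N$, the map $a\mapsto T_a\in\mathrm{End}(S(V))$ is a polynomial function over $\bF_p$ of degree at most $\frac12\sum k_j$.
\end{lem}
\begin{proof}
The union of the $\cH_a$ with $\deg a=N$ is a disjoint union of $\bF_p$-affine spaces of dimension $2fN$, indexed by $\deg\alpha$. On each of them the determinant is quadratic, and $\mu v$ has degree at most $\sum k_j$. A polynomial of degree less than $n(p-1)$ has sum zero over $\bF_p^n$. So Lemma \ref{Heil} gives $\sum_ag(a)T_a=0$ for every polynomial function $g$ with
\[
2\deg g+\textstyle\sum k_j<2fN(p-1).
\]
Write $T_a$ as a polynomial with all exponents less than $p$. If its degree is $e$, the sum is non-zero for the monomial $g$ of degree $fN(p-1)-e$ complementary to a leading monomial. Hence $2e\leq\sum k_j$.
\end{proof}

\begin{prop}\label{Ordinary}
Suppose that the $\tau_j=z_j(t)$ are independent variables. Then $\det(T_t\mid S(V))\in\bar{\bF}_p[\tau_1,\dots,\tau_l]$ is not divisible by any $\tau_j$.
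\end{prop}
\begin{proof}
It suffices to treat $j=1$. The action of $G_0$ on $V$, and hence the space $S(V)$, is defined over $\bar{\bF}_p$. For a multi-index $I=(i_j)$ put $v_I=\bigotimes_jX^{k_j-i_j}Y^{i_j}$. We order multi-indices lexicographically, comparing $i_1$ first. The matrix $\sd=\diag(1,t)$ acts on $v_I$ by $\tau^I$.

Let $N^+$ and $N^-$ be the sums of the upper and lower unipotent matrices in $G_0$, and put $\sw=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Since $q=0$ in $\kk$, the vector $N^-v_I$ involves only indices greater than $I$. Since $k_j<p$, there is a $G_0$-invariant bilinear form $\langle\ ,\ \rangle$ on $V$ such that $(v,v')=\langle v,\sw v'\rangle$ is non-degenerate and diagonal in the basis $(v_I)$.

By projectivity, the norm of $G_0$ maps $S(V)$ isomorphically onto $(\St_0\otimes V)^{G_0}$. Write the image of $\xi$ as $\sum_b[b]\otimes c_b(\xi)$, with $b\in\bP^1(\bF_q)$. We have $c_{gb}=gc_b$ and $\sum_bc_b=0$. Hence $c_\infty$ is injective and $c_0=-N^-c_\infty$. Lemma \ref{Heil} and the relation $[\sw v]=-[v]$ give $T_t[v]=[\sd N^+(1-\sw)v]$. Also
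\[
c_\infty([v])=\sum_{g\in B(\bF_q)}g(\sw-1)v.
\]
The diagonal torus of $G_0$ fixes $\frs$, commutes with $\sd$ and has order $\equiv-1\bmod p$. Therefore $T_t\xi=[\sd c_\infty(\xi)]$. The formula
\[
\{[v],\xi'\}=\langle v,c_0(\xi')-c_\infty(\xi')\rangle=(v,(1+N^-)c_\infty(\xi'))
\]
defines a bilinear form on $S(V)$ which does not depend on $\tau$. We obtain
\[
\{T_t\xi,\xi'\}=(\sd c_\infty(\xi),(1+N^-)c_\infty(\xi')).
\]

Choose a basis $(\xi_n)$ of $S(V)$ over $\bar{\bF}_p$ such that the least indices $I_n$ occurring in $c_\infty(\xi_n)$ are distinct. The least index in $(1+N^-)c_\infty(\xi_n)$ is again $I_n$. By the Cauchy--Binet formula, $\det\{T_t\xi_n,\xi_{n'}\}$ is a non-zero multiple of $\prod_n\tau^{I_n}$ plus lexicographically greater monomials. This determinant is a constant multiple of $\det T_t$.

It remains to see that the first entry of each $I_n$ is zero. The vector $c=c_\infty(\xi_n)$ is fixed by the upper unipotent matrices of $G_0$. Write $c=\sum_iX^{k_1-i}Y^i\otimes c^{(i)}$ and suppose $c^{(0)}=0$. Taking the coefficient of $X^{k_1}$ in $\left(\begin{smallmatrix}1&\beta\\0&1\end{smallmatrix}\right)c$, we get $\sum_i\beta^ic^{(i)}=0$ for all $\beta\in\bF_p$. As $k_1<p$, this forces $c=0$, which is impossible.
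\end{proof}

\section{Connections of rank two}\label{SecConn}

\subsection{The local condition}

Let $Z$ be reduced, $H\in K^\times$, and $\kappa$ a non-zero element of $\Sol(Z/H^2)$. Define a connection on $Ke_0\oplus Ke_1$ by
\begin{equation}\label{EqnConn}
\nabla e_0=-\frac{dH}{H}e_0,\qquad\nabla e_1=\Bigl(\frac{dH}{H}-\frac{dZ}{Z}\Bigr)e_1+\kappa e_0.
\end{equation}
Fix a point $y$, with local ring $\cO_y$ and parameter $u=x-x(y)$. Put $k=\ord_yZ$, $b=\ord_yH$ and $a=\ord_y\kappa$. Let $\vartheta$ be the covariant derivative along $d/du$ if $k=0$, and along $u\,d/du$ if $k>0$. We call a $\vartheta$-stable $\cO_y$-lattice $E$ containing $e_1$ \emph{good} if the following holds.
\begin{itemize}
\item For $k=0$, the module $\bigwedge^2E$ is generated by $e_0\wedge e_1$.
\item For $k>0$, it is generated by $ue_0\wedge e_1$, and the eigenvalues of $\vartheta$ on $E/uE$ are $1$ and $-k$.
\end{itemize}

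\begin{lem}\label{Good}
\begin{enumerate}
\item If there is a good lattice at $y$, then $a\geq\rho(k,b)$.
\item Suppose that $H$ is reduced and prime to $Z$, and that $\kappa$ satisfies (A2). Then there is a good lattice at every point.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The sublattice $E'$ spanned by $e_1$ and $\vartheta e_1$ has colength $a$ in $E$. Thus $a\geq0$ and $u^aE\subseteq E'$. The linear form $\ell$ with $\ell(e_0)=0$ and $\ell(e_1)=H/Z$ is horizontal. Write $\ell(E)=u^c\cO_y$ and $\ell(E')=u^{c+j}\cO_y$, so that $0\leq j\leq a$.

If $k>0$, then $c+j=b-k$, and $c$ is an eigenvalue of $\vartheta$ on $E/uE$. Hence $j$ is congruent to $b-k-1$ or $b$ modulo $p$. If $k=0$, then $p\mid c$, because $\ell(E)$ is stable under $d/du$. We may assume $p\nmid b$, and then $c+j=b-1$. In both cases $j\geq\rho(k,b)$.

(2) For $k>0$ take the span of $ue_0$ and $e_1$. Let $k=0$ and put $\eta=Z\kappa/H^2$. This differential has a pole of order at most $b+1$, and $\cC\eta$ is regular at $y^p$. So there is a function $g$ with a pole of order at most $b$ such that $\eta-dg$ is regular at $y$. The vectors $e_0'=He_0$ and $e_1'=(Z/H)e_1-ge_0'$ satisfy $\nabla e_0'=0$ and $\nabla e_1'=(\eta-dg)e_0'$. They span a good lattice.
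\end{proof}

\begin{prop}\label{Special}
Let $(Z,H)$ be an admissible pair over an algebraic closure of $\kk((s))$. Suppose that $Z$ and $H$ are coprime, that their roots take values in $\kk[[s]]$, and that distinct roots of $Z$ remain distinct modulo $s$. Then $(\bar Z,\bar H^\red)$ is admissible, where the bar denotes reduction modulo $s$.
\end{prop}
\begin{proof}
Condition (A1) is clear. Choose $\kappa$ as in (A2) over $\kk[[s]]$, with $\bar\kappa\neq0$. Then $\bar\kappa\in\Sol(\bar Z/\bar H^2)$ by (\ref{EqnPoly}). We work on one component of $R$.

Let $E_1$ be the $\kk((s))[x]$-lattice given by Lemma \ref{Good} (2) at the roots of $ZH$, and spanned by $e_0,e_1$ elsewhere. Let $E_2$ be the span of $e_0,e_1$ over the localization of $\kk[[s]][x]$ at $(s)$. Then $E=E_1\cap E_2$ is a finitely generated reflexive module over the regular two-dimensional ring $\kk[[s]][x]$. Hence it is locally free.

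Let $Z^\flat$ be the product of the distinct $\pi_z$ dividing $Z$. The module $E$ contains $e_1$ and is stable under the covariant derivative along $Z^\flat d/dx$. Its determinant is generated by $Z^\flat e_0\wedge e_1$, since this holds in codimension one. At a root $z$ of $Z$, the characteristic polynomial of the residue on the free $\kk[[s]]$-module $E/\pi_zE$ can be computed after inverting $s$. Therefore $E/sE$ is a good lattice at every point for $(\bar Z,\bar H,\bar\kappa)$. Now apply Lemmas \ref{Good} (1) and \ref{Carry}.
\end{proof}

\subsection{Reduction of automorphic isocrystals}

We use the following three results on $F$-isocrystals over a smooth curve over a finite field. Their Frobenius structures are taken with respect to the $p$-th power map, and their coefficients lie in a finite extension of $\bQ_p$.
\begin{itemize}
\item A cuspidal automorphic representation of $\mathit{GL}_2$ over $F$, with central character of finite order and unramified on $U$, corresponds to an overconvergent $F$-isocrystal of rank two on $U$. Its Frobenius eigenvalues are the Satake parameters, and it is irreducible on every non-empty open subset \cite[Theorem 4.2.2]{Abe}.
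\item The functor from overconvergent to convergent $F$-isocrystals is fully faithful \cite[Theorem 1.1]{Ked1}.
\item A convergent $F$-isocrystal with constant Newton polygon has a slope filtration, in which the smallest slope gives a subobject (\cite[\S2.6]{Kat}, \cite[\S4]{Ked2}).
\end{itemize}

\begin{prop}\label{FiniteField}
Let $\kk=\bar{\bF}_p$. Let $Z\neq1$ be reduced and let $\frn$ be the product of the primes below its roots. Let $H$ be the product of a unit of $R$ and a reduced element with no root above a prime factor of $\frn$. If $\chi_H\neq1$ and $\chi_H$ occurs in $S(L_Z)$, then (A2) holds for $(Z,H)$.
\end{prop}
\begin{proof}
\emph{Step 1: the isocrystal.} Put $U=\mathrm{Spec}(A[1/\frn])$. Evaluation on row vectors is a non-zero map $L_Z\to I_\frn$, hence an embedding. So $\chi_H$ occurs in $S(I_\frn)=\St_{\Gamma_1(\frn)}\otimes\kk$, with the scalars acting by $\chi_Z$. Lift it to an eigensystem $(a_P)$ with character $\tilde\varepsilon$ in $\St_{\Gamma_1(\frn)}\otimes\bar{\bQ}_p$. There is an exact sequence
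\[
0\to H_1(\Gamma_1(\frn),\bar{\bQ}_p)\to\St_{\Gamma_1(\frn)}\otimes\bar{\bQ}_p\to\bar{\bQ}_p[\Gamma_1(\frn)\backslash\bP^1(F)].
\]
On the last term the eigenvalues at $P\nmid\frn$ are $\psi_1(P)+|P|\psi_2(P)$, with Dirichlet characters $\psi_1,\psi_2$ modulo $\frn$.

Suppose that $\chi_H$ agrees on $U$ with a Dirichlet character $\psi$ modulo $\frn$. Lemma \ref{Unique} (2), applied with the reduced element $Z_\psi$, shows that $H$ has no root on $U$. So $\chi_H(a)=c^{\deg a}$, and taking $a\equiv1\bmod\frn$ gives $c=1$. This case was excluded.

Therefore $(a_P)$ occurs in $H_1$. This group is the space of cuspidal harmonic cochains, so $(a_P)$ belongs to a cuspidal automorphic representation which is unramified on $U$ \cite{Dri,GR}. After a constant twist, we obtain an irreducible overconvergent $F$-isocrystal on $U$ with Frobenius polynomials
\begin{equation}\label{EqnFrob}
X^2-a_PX+|P|\tilde\varepsilon(P).
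\end{equation}
Its slopes are $0$ and $1$ on the open set $U'\subseteq U$ where $\chi_H(P)\neq0$.

\emph{Step 2: the differential.} Let $\cO$ be the ring of integers of a sufficiently large coefficient field, with uniformizer $\varpi$. Let $\cA$ be the $p$-adic completion of $W(\bF_q)[t,1/\tilde\frn]\otimes_{\bZ_p}\cO$, where $\tilde\frn$ lifts $\frn$. Define $\cA'$ in the same way for $U'$. Let $\varphi$ be the $\cO$-linear lift of $\sigma$ with $\varphi(t)=t^p$. The isocrystal gives a projective $\cA[1/p]$-module $\cD$, with a connection and a horizontal $\varphi$-linear map $\Phi$.

The rings $\cA[1/p]$ and $\cA'[1/p]$ are products of principal ideal domains. By the slope filtration, $\cD$ has a basis over $\cA'[1/p]$ with
\begin{align*}
\Phi e_0&=\alpha e_0,&\Phi e_1&=p\beta e_1+p\alpha ge_0,\\
\nabla e_0&=\lambda_0e_0,&\nabla e_1&=\lambda_1e_1+\kappa e_0,
\end{align*}
where $\alpha,\beta$ are units of $\cA'$. Horizontality means that
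\begin{gather}
\lambda_0+d\alpha/\alpha=\varphi\lambda_0,\qquad\lambda_1+d\beta/\beta=\varphi\lambda_1,\notag\\
(\beta/\alpha)\kappa+dg+g\,\varphi(\lambda_0-\lambda_1)=p^{-1}\varphi\kappa.\label{EqnHor}
\end{gather}
Since $\varphi$ is divisible by $p$ on differentials, $\lambda_0$ and $\lambda_1$ are integral. They are congruent to $-d\alpha/\alpha$ and $-d\beta/\beta$ modulo $p$.

Replacing $e_1$ by $e_1+pce_0$ with $c\in\cA'[1/p]$ adds $\varphi(c)-p\beta c/\alpha$ to $g$. This expression is an isometric linear function of $c$ for the Gauss norm, so its image is closed. As the norm is discrete, we can choose $e_1$ such that $|g|$ is minimal. If $g$ and $\kappa$ were both zero, the convergent isocrystal on $U'$ would split. This contradicts irreducibility and full faithfulness. After multiplying $e_0$ by a power of $\varpi$, we may thus assume $\max(|g|,|\kappa|)=1$.

Denote reduction modulo $\varpi$ by a bar. If $\bar\kappa=0$, then $\bar g\neq0$, and (\ref{EqnHor}) gives $d\bar g=0$. Then $\bar g$ lies in the image of $\sigma$, which contradicts minimality. Hence $\bar\kappa\neq0$. Since $p^{-1}\varphi(h\,dt)=\varphi(h)t^{p-1}dt$, applying $\cC$ to the reduction of (\ref{EqnHor}) gives $\bar\kappa\in\Sol(\bar\beta/\bar\alpha)$.

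\emph{Step 3: the local conditions.} Put $\Lambda=\cA'e_0\oplus\cA'e_1$ and $\cD_0=\cD\cap\Lambda$. Then $\cD_0$ is commensurable with any $\cA$-lattice in $\cD$, so it is finitely generated. It is stable under $\nabla$ and $\Phi$. Its reduction embeds in $\Lambda/\varpi\Lambda$, so it is projective. On $\bigwedge^2\cD_0$ the linearization of $\Phi/p$ is an isomorphism, because this is so after inverting $p$ and at the generic points of the special fiber.

Let $E$ be the extension of $\cD_0/\varpi\cD_0$ to $\kk$. It is an $R[1/\frn]$-lattice in $Ke_0\oplus Ke_1$, and $\Phi$ kills $e_1$. Rescale $e_0$ and $e_1$ by elements of $K^\times$, so that $e_1$ generates $E\cap Ke_1$ and $e_0$ generates the projection of $E$ to $Ke_0$. This multiplies $\bar\alpha$ and $\bar\beta$ by coboundaries, and $\bar\kappa$ changes according to (\ref{EqnGauge}).

Now $H_0=\bar\alpha$ is regular on $U$, and $Z_0=\bar\alpha\bar\beta$ is a unit on $U$. For $P\nmid\frn$, the trace of Frobenius at $P$ reduces to $\chi_{H_0}(P)$. Its determinant divided by $|P|$ reduces to $\chi_{Z_0}(P)$. By (\ref{EqnFrob}),
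\[
\chi_{H_0}(P)=\chi_H(P),\qquad\chi_{Z_0}(P)=\chi_Z(P)\qquad(P\nmid\frn).
\]
By Lemma \ref{Unique} (2), $Z_0/Z$ is the coboundary of a unit on $U$. Rescaling $e_1$ once more, we may assume $Z_0=Z$. The same lemma, after division by the constant factor of $H$, gives $H_0=H\partial h$ with $h$ regular on $U$.

The connection on $E$ is now (\ref{EqnConn}) for $(Z,H_0,\bar\kappa)$, and $E$ is good at all points of $U$. By Lemmas \ref{Good} (1) and \ref{Carry}, the differential $h^2\bar\kappa\in\Sol(Z/H^2)$ satisfies the inequalities of (A2) on $U$. Above a prime $P\mid\frn$ the function $Z/H^2$ is regular and has a zero. So $h^2\bar\kappa$ is regular there by Lemma \ref{SolProp} (2). This is the required inequality, since $\rho(k,0)=0$.
\end{proof}

\section{Admissibility of eigensystems}\label{SecNec}

\subsection{Generic eigensystems}

\begin{prop}\label{Generic}
Let $Z=\prod_{j=1}^l\pi_{z_j}^{k_j}$ with $l\geq1$ and $1\leq k_j\leq p-1$. Suppose that the $\tau_j=z_j(t)$ are algebraically independent over $\bF_p$. Then every eigensystem $\chi$ of $S(L_Z)$ equals $\chi_H$, where $(Z,H)$ is admissible and $H$ is prime to $Z$.
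\end{prop}
\begin{proof}
We may assume that $\kk$ is an algebraic closure of $\bar{\bF}_p(\tau_1,\dots,\tau_l)$. The values of $\chi$ are integral over $\bar{\bF}_p[\tau]$.

\emph{Step 1: specialization to $\tau=0$.} Choose an absolute value $|\cdot|_0$ on $\kk$ with $|\tau_j|_0<1$ for all $j$. Over its residue field, the action on the coefficient module factors through $M_2(\bF_q)$. The inverse of the identification (\ref{EqnFinite}) is then induced by the reduction map $\bP^1(F)\to\bP^1(\bF_q)$ at $t$. This map is equivariant for $M_a$ if $t\nmid a$, and $\Gamma\backslash M_a$ has cardinality $\equiv1\bmod p$. So $T_a$ acts on $(\St_0\otimes V)_{G_0}$ as $\diag(a(0),1)$. The reduction $\bar\chi$ of $\chi$ therefore satisfies
\begin{equation}\label{EqnZero}
\bar\chi(a)=\epsilon(a(0))\qquad(t\nmid a)
\end{equation}
for a character $\epsilon$ of $\bF_q^\times$. Since the scalar matrix $c$ lies in $\diag(c^2,1)G_0$, we have $\epsilon^2=\chi_Z$ on $\bF_q^\times$.

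Suppose $\chi=1$. Then $(Z,1)$ satisfies (A1), so the $m_i=m_i(Z)$ are positive integers. The map $\kappa\mapsto\cC(Z\kappa)$ preserves the space of $\kappa\in R\,dx$ with $\deg\kappa_i\leq m_i$. It permutes the $f$ top coefficients cyclically. Hence it has the eigenvalue $1$, and $(Z,1)$ is admissible. From now on we assume $\chi\neq1$.

\emph{Step 2: the polynomial $H$.} Proposition \ref{Ordinary} gives $\chi(t)\neq0$. By Lemmas \ref{Degree} and \ref{Factor}, we have $\chi=\chi_H$, where $H$ is a unit of $R$ times a reduced element. We claim that its roots $w$ satisfy
\begin{equation}\label{EqnOrbit}
w(t)\neq\tau_j^{p^n}\qquad(1\leq j\leq l,\ n\in\bZ).
\end{equation}
Extend the $\tau_j$-adic absolute value to $\kk$. Then $|\chi(t)|=1$ by Proposition \ref{Ordinary}, and $\prod|H_i|\leq1$ by (\ref{EqnGauss}). If some root had $|w(t)|<1$, we would get $|\chi(t)|=\prod|H_i(0)|<1$. This proves (\ref{EqnOrbit}). In particular $H$ is prime to $Z$.

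\emph{Step 3: condition (A2).} Clearing denominators in the product of the minimal polynomials of the $w(t)$, we get $Q\in\bar{\bF}_p[\tau,X]$ with $Q(\tau,w(t))=0$ for all $w$. As $\tau_j^{p^n}$ is purely inseparable over $\bar{\bF}_p(\tau)$, (\ref{EqnOrbit}) gives $Q(\tau,\tau_j^{p^n})\neq0$.

For $|n|\leq N/2$ this is a polynomial of degree $O(p^{N/2})$, if we take $\tau_j^{p^n}$ as a variable when $n<0$. It therefore vanishes on a proportion $O(p^{-N/2})$ of $\bF_{p^N}^l$. So the tuples in $\bF_{p^N}^l$ at which $Q(\tau,\tau_j^{p^n})\neq0$ for all $j$ and $n$ have proportion $1-O(Np^{-N/2})$. As $N$ varies they form a Zariski dense set.

Choose $a$ with $\chi(a)\neq1$. Let $B\subseteq\kk$ be a finitely generated $\bar{\bF}_p[\tau]$-algebra over which $H$ splits into linear factors. We may assume that $\chi(a)-1$, the leading coefficients of $H$, and the non-zero differences of the roots of $ZH$ are units in $B$. The closed points of $\mathrm{Spec}(B)$ over the above set are dense. At each of them the roots of $H$ and of $Z$ lie above different primes, so Proposition \ref{FiniteField} applies.

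By Lemma \ref{SolProp} (1) and (\ref{EqnPoly}), condition (A2) at any point of $\mathrm{Spec}(B)$ says that one fixed matrix over $B$ has a non-zero kernel there. Hence (A2) holds at the generic point. Let $\kappa$ be a solution.

\emph{Step 4: normalization and (A1).} Let $c$ be the product of the leading coefficients of the $H_i$. By (\ref{EqnGauss}) and (\ref{EqnZero}) we have $\prod|H_i|_0=1$. After multiplying $H$ by a constant coboundary, we may assume that each $|H_i|_0$ is one. By (\ref{EqnZero}) and Lemma \ref{Unique} (2) with $\frn=t$, the reductions $\bar H_i$ are monomials. Scale $\kappa$ so that $\bar\kappa\neq0$. Lemma \ref{SolProp} (1) and (3) give
\[
m_i(\bar Z/\bar H^2)=\deg\bar\kappa_i\leq\deg\kappa_i\leq m_i(Z/H^2).
\]
Since $\deg\bar H_i\leq\deg H_i$ for all $i$, the first term is at least the last. So equality holds throughout, and $\deg\bar H_i=\deg H_i$. In particular the $m_i(Z/H^2)$ are integers, which is (A1).

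It also follows that $c$ is a unit, and (\ref{EqnZero}) gives $\bar c=1$. Comparing top coefficients in $\cC(Z\kappa/H^2)=\kappa$ on all components gives $c^2=1$. Hence $c=1$, and $H$ is a constant coboundary times a reduced element. This element has the required properties.
\end{proof}

\subsection{Specialization}

\begin{cor}\label{Lift}
Let $z_1,\dots,z_l$ be points, not necessarily distinct, with $l\geq 1$. Let $\chi$ occur in $S(\bigotimes_j\Sym^{k_j}(z_j))$, where $1\leq k_j\leq p-1$. Then there are an algebraically closed field $\kk'\supseteq\kk$ and lifts $\tilde z_j:A\to\kk'[[s]]$ of the $z_j$ with the following properties.
\begin{enumerate}
\item The $\tilde z_j(t)$ are algebraically independent over $\kk$.
\item There is an admissible pair $(\tilde Z,\tilde H)$ with $\tilde Z=\prod\pi_{\tilde z_j}^{k_j}$, such that $\tilde H$ is prime to $\tilde Z$, has its roots in $\kk'[[s]]$ and satisfies $\chi_{\tilde H}\equiv\chi\bmod s$.
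\end{enumerate}
\end{cor}
\begin{proof}
Let $\kk'$ be an algebraic closure of $\kk(u_1,\dots,u_l)$ and put $\tilde z_j(t)=z_j(t)+u_js$. Lift $\chi$ to a finite extension of $\kk'((s))$, and apply Proposition \ref{Generic}. The roots of $\tilde H$ are integral by (\ref{EqnGauss}). A finite extension containing them is again a Laurent series field over $\kk'$, and we rename its uniformizer $s$.
\end{proof}

\begin{thm}\label{Necessity}
For any $\kk$ and any reduced $Z$, every eigensystem of $S(L_Z)$ equals $\chi_H$ for a unique reduced $H$, and $(Z,H)$ is admissible.
\end{thm}
\begin{proof}
For $Z=1$ the space is zero by (\ref{EqnFinite}). Otherwise Corollary \ref{Lift} and Proposition \ref{Special} give such an $H$ over $\kk'$. It is unique by Lemma \ref{Unique} (3). Hence it is fixed by $\mathrm{Aut}(\kk'/\kk)$, and so is defined over $\kk$. Condition (A2) is linear and descends to $\kk$.
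\end{proof}

\section{Modularity of admissible pairs}\label{SecSuf}

\subsection{The variety of solutions}

Fix integers $d_i\geq0$ for $i\in\bZ/f\bZ$. Fix integers $k_1,\dots,k_\nu$ with $2\leq k_j\leq p-1$, each assigned to a component of $R$. We allow $\nu=0$, which is the only case if $p=2$. Let $n_i$ be the sum of the $k_j$ assigned to the $i$-th component. Choose an integer $m\geq1$ with $m\geq2n_i$ for all $i$, and put
\[
n_i'=2d_i+(p-1)m-n_i\geq2d_i,\qquad l=\nu+\sum_in_i'.
\]
We consider tuples $(\mathbf{z},Z_1,H,r,G)$ of the following kind.
\begin{itemize}
\item $\mathbf{z}=(z_1,\dots,z_\nu)$ consists of distinct points on the assigned components. We call them marked, and put $Z_0=\prod\pi_{z_j}^{k_j}$.
\item $Z_1$ and $H$ are normalized, with components of degrees $n_i'$ and $d_i$.
\item $r,G\in R$ satisfy $r_i\neq0$, $\deg r_i<m$ and $\deg G_i<d_i+pm$.
\end{itemize}
With a prime denoting $d/dx$, put
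\[
\Xi=H^2\sigma(r)x^{p-1}+HG'-H'G.
\]
For a point $y$ with $u=x-x(y)$, put
\[
G_y=G+H\sigma(r)\,\frac{x^p-u^p-(x-u)^p}{p},
\]
where the fraction is read as an integral polynomial in $x$ and $u$. On the component of $y$ we have
\begin{equation}\label{EqnLocal}
\Xi=H^2\sigma(r)u^{p-1}+HG_y'-H'G_y.
\end{equation}
Let $\cY$ be the algebraic set of tuples which satisfy the following two conditions.
\begin{itemize}
\item[(Y1)] At each marked point $z_j$, the polynomials $H$ and $G_{z_j}$ are linearly dependent over $\kk$ modulo $u^{k_j+1}$.
\item[(Y2)] $\Xi=rZ_0Z_1$.
\end{itemize}
Let $Y$ be the closure of its image in the space of triples $(\mathbf{z},Z_1,H)$.

\begin{prop}\label{Irred}
If $\cY$ is non-empty, then it is irreducible of dimension $l+fm+1$, and $Y$ is irreducible of dimension at most $l$.
\end{prop}
\begin{proof}
\emph{A lower bound.} The matrices of size $2\times(k+1)$ and rank at most one have codimension $k$. So all components of the locus (Y1) have codimension at most $\sum n_i$. On this locus $Z_0$ divides $\Xi$, by (\ref{EqnLocal}). The equation $\Xi/Z_0=rZ_1$ has $m+n_i'$ coefficients on the $i$-th component. The top one says that $r_i$ and $r_{i+1}$ have the same coefficient of $x^{m-1}$, and one of these $f$ equations is redundant. Hence every component of $\cY$ has dimension at least
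\[
\nu+\sum_i(n_i'+2d_i+m+pm)-\sum_i(n_i+m+n_i')+1=l+fm+1.
\]

\emph{A stratification.} Let $B$ be the space of triples $(\mathbf{z},H,r)$ in which the $r_i$ have the same coefficient of $x^{m-1}$. It is irreducible of dimension $\nu+\sum d_i+f(m-1)+1$. For a point $y$ put $a=\ord_yr$, $b=\ord_yH$ and $k=\ord_yZ_0$. Put also $a_{\infty,i}=m-1-\deg r_i$. These last numbers are either all zero or all positive.

Stratify $B$ by the pattern of these multiplicities. A stratum is parametrized by the positions of the distinct roots of $rHZ_0$ and by the leading coefficients of $r$. Its codimension is $c_\infty+\sum_yc_y$, where $y$ runs through these roots and
\[
c_y=\begin{cases}a+b&(y\text{ marked}),\\a+b-1&(y\text{ unmarked}).\end{cases}
\]
Here $c_\infty=0$ if the $a_{\infty,i}$ vanish, and $c_\infty=1+\sum_i(a_{\infty,i}-1)$ otherwise.

\emph{The fibers.} Over a point of $B$, the element $Z_1$ is determined by $G$, and $G$ is subject to affine linear conditions. At a root $y$ of $rZ_0$ they are $\Xi\equiv0\bmod u^{a+k}$, together with (Y1) if $y$ is marked. They depend only on $G$ modulo $u^{a+k+1}$. Write their rank as $a+k-\delta_y$. At the other points put $\delta_y=0$.

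The remaining condition is that $\Xi/(rZ_0)$ be monic of degree $n_i'$ on each component. Write $G_i/H_i=\sum_{j\geq1}g_jx^{pm-j}$. Since $\Xi/H^2=\sigma(r)x^{p-1}+(G/H)'$, this condition prescribes $jg_j$ for $1\leq j\leq a_{\infty,i}$. It depends on the top $a_{\infty,i}$ coefficients of $G_i$. Its total rank is $\sum a_{\infty,i}-\delta_\infty$, with $\delta_\infty=\sum_i\lfloor a_{\infty,i}/p\rfloor$.

On the $i$-th component all these jets have total length at most $2(m-1+n_i)\leq pm$. By interpolation they can be prescribed independently. Thus a non-empty fiber is an affine space of dimension
\[
\sum_i\bigl(d_i+pm-(m-1)-n_i\bigr)+\delta_\infty+\sum_y\delta_y.
\]
So the part of $\cY$ over a stratum has dimension at most
\begin{equation}\label{EqnDim}
l+fm+1+(\delta_\infty-c_\infty)+\sum_y(\delta_y-c_y),
\end{equation}
where we take the largest value of each $\delta_y$ on the stratum.

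\emph{The local ranks.} Clearly $\delta_\infty\leq c_\infty$, with strict inequality if $c_\infty>0$. If $b=0$, the conditions at $y$ prescribe $(G/H)'$ modulo $u^{a+k}$, and this implies (Y1). So $\delta_y=\lfloor(a+k)/p\rfloor$. If $b>0$, we have the following estimates.
\begin{itemize}
\item If $y$ is unmarked, $b=1$ and $a\geq1$, one condition is $G(y)=0$. So $\delta_y\leq a-1<c_y$.
\item If $y$ is unmarked and $b\geq2$, then $\delta_y\leq a<c_y$.
\item If $y$ is marked and $b\leq k$, then (Y1) has rank $k$. So $\delta_y\leq a<c_y$.
\item If $y$ is marked and $b>k$, then $\delta_y\leq a+k<c_y$.
\end{itemize}
It follows that $\delta_y\leq c_y$ always, and that $\delta_y=0$ if $c_y=0$. The only cases with $\delta_y=c_y>0$ are $(k,a,b)=(p-1,1,0)$ at a marked point, and $(k,a,b)=(0,2,0)$ for $p=2$.

In these two cases $H(y)\neq0$ and $\Xi\equiv0\bmod u^p$. By (\ref{EqnLocal}), the coefficient of $u^{p-1}$ in $\Xi/H^2$ is $r(y^p)$. So the fiber is empty unless $y^p$ is a root of $r$. This is a proper closed condition on the positions of the roots, and the bound (\ref{EqnDim}) improves by one.

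Therefore the part of $\cY$ over any stratum other than the open one has dimension less than $l+fm+1$. Over the open stratum the non-empty fibers are affine spaces of dimension $l+fm+1-\dim B$. By the lower bound, every component of $\cY$ dominates $B$ and contains the generic fiber. This proves the first assertion.

The transformations $(r,G)\mapsto(cr,cG+H\sigma(g))$, with $c\in\kk^\times$ and $\deg g_i<m$, preserve $\cY$ and act freely. So the non-empty fibers of $\cY\to Y$ have dimension at least $fm+1$. This gives the second assertion.
\end{proof}

\begin{lem}\label{InY}
Let $(\mathbf{z},Z_1,H)$ be a triple as above, over any algebraically closed extension of $\kk$, and put $Z=Z_0Z_1$. Suppose that $H$ is reduced and that $Z_1$ is prime to $Z_0$. Suppose that there is a non-zero $\kappa\in\Sol(Z/H^2)\cap R\,dx$ such that at every root $y$ of $H$ we have $\ord_yZ<p$ and $\ord_y\kappa\geq\rho(\ord_yZ,\ord_yH)$. Then the triple lies in $Y$.
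\end{lem}
\begin{proof}
Write $\kappa=r\,dx$ and $\eta=Z\kappa/H^2$. We have $m_i(Z/H^2)=m$, so $\deg r_i<m$ and $\deg\eta_i\leq pm$. The differential $\eta-\sigma(r)x^{p-1}dx$ is killed by $\cC$. So it equals $dg$ for a function $g$ whose partial fraction expansion has no exponent divisible by $p$. Then $\deg g_i<pm$.

Let $y$ be a root of $H$ of order $b$, and put $k=\ord_yZ$. We have $\rho(k,b)=b$ if $b\leq k$, and $\rho(k,b)=b-k-1$ otherwise. In both cases $\ord_y\eta\geq-b-1$, so $g$ has a pole of order at most $b$. Hence $G=gH$ is a polynomial with $\deg G_i<d_i+pm$, and (Y2) holds.

At a marked point $y$, condition (Y1) is automatic if $b>k$. If $0\leq b\leq k$, then
\[
d(G_y/H)=\eta-\sigma(r)u^{p-1}du
\]
has order at least $k-b$, and $G_y/H$ is regular. As $k-b<p$, this function is constant modulo $u^{k-b+1}$. This gives (Y1).
\end{proof}

\subsection{Propagation of modularity}

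\begin{prop}\label{YModular}
For every $(\mathbf{z},Z_1,H)\in Y$, the eigensystem $\chi_H$ occurs in $S(L_{Z_0}\otimes\Std(Z_1))$.
\end{prop}
\begin{proof}
We first construct one modular point of $Y$. Consider marked points $\mathbf{z}$ and a normalized element $Z_2$ with components of degrees $n_i'-2d_i$. The components of $Z_0Z_2$ have degree $(p-1)m$. When all roots are specialized to $x=0$, the space $\Sol(Z_0Z_2)\cap R\,dx$ has dimension at most one, by Lemma \ref{SolProp} (3). By semicontinuity we can choose distinct marked points and $Z_2$ over $\kk$ with the same property.

Over an extension of $\kk$, choose a normalized element $W$ with components of degrees $d_i$, whose roots are algebraically independent over $\kk$. The determinant is a composition factor of $\Sym^1(w)^{\otimes2}$. So Lemma \ref{Eis} shows that $\chi_W$ occurs in $S(L_{Z_0}\otimes\Std(Z_2W^2))$. Apply Corollary \ref{Lift} to this eigensystem. We get an admissible pair $(\tilde Z_0\tilde Z_1,\tilde H)$, where the $l$ distinct roots of $\tilde Z_0\tilde Z_1$ are algebraically independent over $\kk$.

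We claim that $\deg\tilde H_i=d_i$. Let $H_0$ be the reduction of $\tilde H$. By (\ref{EqnPoly}) there is a non-zero polynomial differential $\kappa_0\in\Sol(Z_0Z_2W^2/H_0^2)$. Since $\chi_{H_0}=\chi_W$, Lemma \ref{Unique} (2) gives $H_0=W\partial g$ with a polynomial $g$. As $\chi_W(P)\neq0$ for all $P$, the same lemma shows that $g$ is either constant or vanishes at a root of $W$.

Now $g^2\kappa_0$ is a non-zero polynomial element of $\Sol(Z_0Z_2)$. By our choice it is a multiple of a differential defined over $\kk$. So it cannot vanish at a root of $W$. Hence $g$ is constant, which proves the claim.

By Lemma \ref{InY}, $(\tilde{\mathbf{z}},\tilde Z_1,\tilde H)$ is a point of $Y$. It has transcendence degree at least $l$ over $\kk$. By Proposition \ref{Irred} it lies over the generic point of $Y$, and by construction the assertion holds there.

Consider the finite cover of $Y$ obtained by ordering the roots of $Z_1$. The locus where $\chi_H$ occurs in $S(L_{Z_0}\otimes\Std(Z_1))$ is closed in this cover. Its image in $Y$ is closed and contains the generic point, so it is all of $Y$.
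\end{proof}

\begin{thm}\label{Sufficiency}
If $(Z,H)$ is admissible, then $\chi_H$ occurs in $S(L_Z)$.
\end{thm}
\begin{proof}
Let $\kappa$ be as in (A2) and put $\psi=Z/H^2$. We choose an auxiliary prime $\wp$ as follows.

\emph{Case 1: $\psi$ is not a coboundary.} By Lemma \ref{Unique} (1), there are infinitely many primes $\wp$ such that $ZH$ has no root above $\wp$ and $\chi_H(\wp)^2\neq\chi_Z(\wp)$. Take any of them, and put $Z^*=Z$.

\emph{Case 2: $\psi=\partial h$.} Then $\kappa/h\in\Sol(1)$. By Lemma \ref{SolProp} (4) it has a pole at every point above some prime $\wp$. As $\kappa$ is regular, $h$ vanishes at all these points. Since
\[
\sum_{y\mid\wp}(\ord_yZ-2\,\ord_yH)=(p-1)\sum_{y\mid\wp}\ord_yh,
\]
we get $\ord_yZ=p-1$ and $\ord_yH=0$ for all $y\mid\wp$. Write $Z=Z^*Z_\wp$.

In both cases $\chi_H(\wp)\neq0$. The numbers $m_i=m_i(\psi)$ are integers by (A1). Each component of $R$ has $\deg\wp$ points above $\wp$. For a large integer $N$, let $g$ be the normalized element with roots only above $\wp$, of order $N-m_i$ at one such point of the $i$-th component and of order $N$ at the others. Then $\partial g$ is normalized and vanishes at every point above $\wp$. Moreover $m_i(\psi\,\partial g)=m$ for all $i$, where $m=N\deg\wp$.

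Mark the roots of $Z^*$ of multiplicity at least two, and let $Z_0$ be the corresponding factor of $Z^*$. Write $Z\partial g=Z_0Z_1$ and put $d_i=\deg H_i$. For $N$ large we are in the situation of Proposition \ref{Irred}, and Lemma \ref{InY} applies to the solution $g\kappa$. By Proposition \ref{YModular}, $\chi_H$ occurs in
\[
S(L_{Z_0}\otimes\Std(Z_1))=S(L_{Z^*}\otimes W),\qquad W=\Std(Z\partial g/Z^*).
\]
The matrix $\diag(a,0)$ acts on the line $\se W$ by the trivial character modulo $\wp$. By Lemma \ref{Hida}, $\chi_H$ occurs in $S(L_{Z^*}\otimes L_{Z_\wp})$. In Case 2 this space is $S(L_Z)$, and we are done.

In Case 1, Lemma \ref{Hida} shows that $\chi_H$ occurs in $S(L_Z\otimes I_{\wp,1})$. By Lemma \ref{Old}, some eigensystem of $S(L_Z)$ agrees with $\chi_H$ away from $\wp$. There are infinitely many choices of $\wp$ and finitely many eigensystems. So one eigensystem serves for two different primes, and it equals $\chi_H$.
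\end{proof}

This completes the proof of Theorem \ref{Main}.

\section{Eigensystems of Drinfeld cuspforms}\label{SecApp}

\subsection{Classification}

Let $V_k$ be the linear dual of $\Sym^{k-2}(\theta)$, on which a matrix acts by the transpose of the action of its adjugate. It has the same composition factors as $\Sym^{k-2}(\theta)$.

By Teitelbaum \cite{Tei1} and B\"ockle \cite{Boe1}, the residue map identifies $S_k(\Gamma_1(\frn))$ with the space of $\Gamma_1(\frn)$-invariant harmonic cocycles with values in $V_k$, and this space is isomorphic to $(\St\otimes V_k)_{\Gamma_1(\frn)}$. For groups with prime-to-$p$ torsion, see \cite{BGP}. The inverse of the second isomorphism sends a geodesic with coefficient in $V_k$ to the sum of its translates. So a double coset acting on forms, through the slash operator with the factor $\det^{k-1}$, corresponds to the adjugate double coset acting on coinvariants. The module $I_\frn$ is induced from the stabilizer $\Gamma_1(\frn)$ of $(0,1)$. Thus Shapiro's lemma and the exactness of $S$ give
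\[
S_k(\Gamma_1(\frn),\varepsilon)\simeq S(V_k\otimes I_{\frn,\varepsilon}),
\]
compatibly with $T_P$ for all $P$.

The right-hand side is defined over $\bar{\bF}_p[\theta(t)]$. Fix a place of the algebraic closure of $F$ above a prime $\wp$. By the lifting statement after (\ref{EqnFinite}), the reductions of the eigensystems at this place are exactly the eigensystems of the analogous space over $\bar{\bF}_p$, formed with the reduction of $\theta$. From the exactness of $S$, Lemma \ref{JH} and Theorem \ref{Main} we obtain the following theorem.

\begin{thm}\label{AllSlopes}
Let $k\geq2$. The eigensystems occurring in $S_k(\Gamma_1(\frn),\varepsilon)$ are exactly the $\chi_D\chi_H$, where $L_Z(D)$ is a composition factor of $\Sym^{k-2}(\theta)\otimes I_{\frn,\varepsilon}$ and $(Z,H)$ is admissible. Their reductions at a place above $\wp$ are given by the same rule over $\bar{\bF}_p$, with $\theta$ replaced by its reduction.
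\end{thm}

\begin{proof}[Proof of Theorem \ref{MainDMF}]
By Lemma \ref{Hida} we may replace $I_{\frn,\varepsilon}$ by $L_{Z_\varepsilon}$. For $0\leq a\leq p-1$, a comparison of characters shows that $\Sym^{a+pb}(\theta)$ has the same composition factors as the direct sum of
\[
\Sym^a(\theta)\otimes\Sym^b(\theta^p)\quad\text{and}\quad{\det}^{a+1}\otimes\Sym^{p-2-a}(\theta)\otimes\Sym^{b-1}(\theta^p),
\]
where $\Sym^{-1}=0$. By induction, the composition factors of $\Sym^n(\theta)$ are the modules $L_{\Theta_{n-2j}}(\pi_\theta^j)$ with $j\in J_n$. As $\Theta_{n-2j}$ and $Z_\varepsilon$ have no common root, Theorem \ref{Main} gives the result.
\end{proof}

\begin{rmk}
Let $q=p$, $\frn=1$ and $k-2=a+pb$, with $a+b=p+1$ and $2\leq a,b\leq p-1$. Write $T=\theta(t)$. For $Z=\Theta_{k-2}$ and $H=w-t$, Lemma \ref{SolProp} (1) forces $\kappa$ to be a multiple of $dt$. Condition (A2) then says that $Z'(w)=0$ and $Z(w)\neq0$. We obtain the eigensystem $P\mapsto P(bT+aT^p)$. At $P=t$ this agrees with the trace computed in \cite[Example 6.4]{dV1}.
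\end{rmk}

\begin{rmk}
For $q=2$, condition (A1) and the inequalities in (A2) are automatic. The pair $(Z,H)$ is admissible if and only if
\[
(rZ)'=H^2\,r(t^2)
\]
for some polynomial $r\neq0$. Take $k=17$ and $\frn=1$. Let $e_i$ be the elementary symmetric functions of $T,T^2,T^4,T^8$. For $H\neq1$, both $H$ and $r$ must have degree one. We find that the eigensystems of this five-dimensional space are $1$ and $P\mapsto P(w)$, where
\[
(w^2+e_2)(w^2+e_3)=e_4(1+e_1).
\]
\end{rmk}

\subsection{Level lowering}\label{SubsecLevel}

\begin{proof}[Proof of Theorem \ref{MainLevel}]
We have $I_{\frn\wp^r,\varepsilon}=I_{\frn,\varepsilon}\otimes I_{\wp^r,1}$. By Theorem \ref{AllSlopes} there are composition factors $L_{Z_1}(D_1)$ of $V_k\otimes I_{\frn,\varepsilon}$ and $L_{Z_2}(D_2)$ of $I_{\wp^r,1}$, and an admissible pair $(Z_1Z_2,H_1H_2)$, such that
\[
\lambda_P=\chi_{D_1H_1}(P)\chi_{D_2H_2}(P).
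\]
Here the elements with index $2$ have all their roots above $\wp$, and those with index $1$ have no root there.

By Lemma \ref{Unique} (1), $D_1H_1D_2H_2/H$ is a coboundary. Separating the roots above $\wp$ from the others, we see that $D_2H_2$ is a coboundary and that $\chi_{D_1H_1}(P)=\chi_H(P)$ for all $P$. Scalars prime to $\wp$ act trivially on $I_{\wp^r,1}$, so $Z_2D_2^2$ is a coboundary as well. Hence $Z_2/H_2^2=\partial g$, where $g$ has zeros and poles only above $\wp$. In particular $(Z_1,H_1)$ satisfies (A1).

Let $\kappa$ be as in (A2) for $(Z_1Z_2,H_1H_2)$. Then $\kappa/g\in\Sol(Z_1/H_1^2)$ satisfies the inequalities of (A2) away from $\wp$. By Lemma \ref{SolProp} (2) it has at most simple poles above $\wp$. Multiplying it by $\prod_{y\mid\wp}\pi_y$, whose coboundary is $Z_\wp$, we see that $(Z_1Z_\wp,H_1)$ is admissible. Since $L_{Z_\wp}$ is a composition factor of $I_{\wp,1}$, Theorem \ref{AllSlopes} gives the first assertion.

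The scalar $\wp$ acts on $L_{Z_1}(D_1)$ by $\varepsilon(\wp)\theta(\wp)^{k-2}$. So the assumption of the second assertion means that $\chi_{Z_1}(\wp)\neq\chi_{H_1}(\wp)^2$. In that case $\kappa/g$ is regular above $\wp$ by Lemma \ref{SolProp} (2), and $(Z_1,H_1)$ is admissible. Another application of Theorem \ref{AllSlopes} completes the proof.
\end{proof}

\end{document}
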